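# Hörmander's theorem for jump processes: the sharp condition on the noise, and fast random switching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Hörmander's theorem holds for all equations with bounded smooth coefficients and additive Lévy noise $Z$ if and only if $Z$ satisfies the Hartman–Wintner condition $\operatorname{Re}\psi(\xi)/\log|\xi|\to\infty$. The same holds for multiplicative noise with independent coordinates and exponential moments. Dependent multiplicative noise is treated under a logarithmic condition of Kallenberg type. The Lévy measure may be arbitrarily singular. For randomly switched vector fields we prove a conjecture of Benaïm and Tough: the weak Hörmander condition makes the stationary density $C^k$ under fast switching. We show that $k$ grows linearly with the switching rate, which is optimal.

## 1. Introduction

Bally, Bavouzet and Messaoud [1] integrate by parts in the sizes and times of jumps in order to differentiate $\mathbb E f(x_t)$ for irregular $f$. Their equation is one-dimensional and nondegenerate. The general question behind their work is when jump noise regularizes a degenerate system in any dimension. We address it for Lévy noise and for switched flows, whose only continuous randomness is in the jump times.

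### 1.1. Lévy-driven equations

Let $Z$ be a Lévy process in $\mathbb R^m$ with $\mathbb E e^{i\xi\cdot Z_t}=e^{-t\psi(\xi)}$, Gaussian covariance $a$ and Lévy measure $\nu$. Let $V_0,\dots,V_m$ be $C_b^\infty$ vector fields on $\mathbb R^d$. Consider the canonical (Marcus) equation
$$dx_t=V_0(x_t)\,dt+\sum_{j=1}^mV_j(x_{t-})\diamond dZ^j_t .$$
For constant $V_1,\dots,V_m$ this is the usual equation with additive noise. Put $z\cdot V=\sum_{j\ge1}z_jV_j$ and absorb the drift of $Z$ into $V_0$. The semigroup $P_tf(x)=\mathbb E_xf(x_t)$ has generator
$$\mathcal L=V_0+\tfrac12\sum a_{ij}V_iV_j+\int\big(e^{z\cdot V}-1-\mathbf 1_{|z|\le1}\,z\cdot V\big)\,\nu(dz),\tag{1}$$
where $e^{z\cdot V}$ is composition with the time-one flow. To control large jumps we assume:
$$V_1,\dots,V_m\text{ are constant,}\quad\text{or}\quad\int_{|z|>1}e^{p|z|}\nu(dz)<\infty\ \text{ for all }p.\tag{2}$$

The fields satisfy the uniform Hörmander condition **(H)** if, among them and their iterated brackets, there are finitely many $W_\alpha$ with $\sum_\alpha(W_\alpha(x)\cdot\xi)^2\ge c|\xi|^2$ for all $x,\xi$. They satisfy the parabolic condition **(PH)** if $V_0$ itself is not needed among the $W_\alpha$. In that case $V_0-\partial_t,V_1,\dots,V_m$ satisfy (H) on $\mathbb R^{1+d}$. We write $H^\infty=\bigcap_sH^s$.

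**Theorem A.** *For a Lévy process $Z$ the following are equivalent.*

1. *$\operatorname{Re}\psi(\xi)/\log|\xi|\to\infty$ as $|\xi|\to\infty$.*
2. *$Z_t$ has a density in $H^\infty$ for some $t>0$.*
3. *For every $d$ and every system satisfying (PH) with $V_1,\dots,V_m$ constant, $P_t:H^{-s}\to H^s$ is bounded for all $s,t>0$. In particular $x_t$ has a transition density $p_t\in C_b^\infty(\mathbb R^d\times\mathbb R^d)$.*

*If the coordinates of $Z$ are independent and have all exponential moments, these are also equivalent to:*

4. *The conclusion of 3 holds for all $C_b^\infty$ systems satisfying (PH).*

So, in these classes, Hörmander's theorem holds for every equation as soon as it holds for $dx=dZ$.

Theorem A follows from a quantitative result. Split the coordinates of $Z$ into independent blocks (a single block is allowed), with exponents $\psi_\beta$ and Lévy measures $\nu_\beta$. Fix $\varrho\ge1$. A positive function $\kappa(R)$ is a *gauge* if each block satisfies one of the following for all large $R$.

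- **(C)** The vector fields of the block commute, and $\operatorname{Re}\psi_\beta(\xi)\ge\kappa(R)$ for $|\xi|\ge R$.
- **(K)** For each $0<h\le1/R$ there is a measure $\nu'\le\nu_\beta$, carried by $\{|z|\le h\}$, such that for all unit vectors $e$ of the block,
$$\kappa(R)h^2\le\int(e\cdot z)^2\,\nu'(dz)\le\varrho\,\kappa(R)h^2 .$$

Condition (K) places no restriction on the vector fields. Put $\kappa_*=\liminf_{R\to\infty}\kappa(R)/\log R$.

**Theorem B.** *Assume (2) and let $\kappa$ be a gauge.*

*(a) Under (PH) there is $c>0$, depending only on the fields in (1), on $a$ and on $\varrho$, such that*
$$P_t:H^s\to H^{s+\gamma}\ \text{ is bounded for all }s\in\mathbb R,\quad 0<\gamma<c\,\kappa_*t .$$
*Hence $x_t$ has a density $p_t\in C_b^k(\mathbb R^d\times\mathbb R^d)$ whenever $c\kappa_*t>k+d$.*

*(b) Under (H), if $\kappa(R)\to\infty$ at any rate, every invariant probability measure has a density in $H^\infty$.*

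For example, nondegenerate stable-like small jumps satisfy (K) with $\kappa(R)=cR^\alpha$. The atomic measure $\sum_nn^2\sum_j\delta_{2^{-n}e_{n,j}}$, where each $(e_{n,j})_j$ is any orthonormal basis, satisfies (K) with $\kappa_*=\infty$.

Additive gamma and variance-gamma noises have $0<\kappa_*<\infty$. The linear growth in (a) is optimal: for the gamma process itself, $P_t$ is the Fourier multiplier $(1-i\xi)^{-t}$.

### 1.2. Random switching

Let $v^1,\dots,v^m$ be smooth vector fields on $\mathbb R^d$, and let $\Gamma$ be a compact set that is forward invariant under each of them. Let $Q(x)$ be a smooth family of rate matrices, irreducible for $x\in\Gamma$. Consider the process that follows $\dot x=v^i(x)$ and switches from $i$ to $j$ at rate $\lambda Q_{ij}(x)$.

Let $\pi(x)$ be the invariant law of $Q(x)$. Let $\bar\varphi_t$ be the flow of the averaged field $\bar v=\sum_i\pi_iv^i$, and let $K=\bigcap_{t\ge0}\bar\varphi_t(\Gamma)$ be its attractor.

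**Theorem C.** *Suppose that $v^1,\dots,v^m$ and their iterated brackets span $\mathbb R^d$ at each point of $K$. Then there is $c>0$ such that, for $\lambda\ge1/c$, every stationary law on $\Gamma\times\{1,\dots,m\}$ has densities*
$$\rho_i\in H^{c\lambda-1}(\mathbb R^d).$$
*For constant $Q$, one constant $c$ works for all rate matrices near $Q$.*

Thus $\rho_i\in C^k(\mathbb R^d)$ when $c\lambda>k+1+d/2$, and its derivatives up to order $k$ vanish on $\partial\Gamma$. This proves Conjecture 2.9 of Benaïm and Tough [2].

Linear growth in $\lambda$ is optimal. For $v^1=-x$ and $v^2=1-x$, with both rates equal to $\lambda$, one has $\rho_1\propto x^{\lambda-1}(1-x)^\lambda\mathbf 1_{[0,1]}$.

### 1.3. Previous results and scope

For $Z$ itself, condition 1 of Theorem A is due to Hartman and Wintner [3]. Knopova and Schilling [4] showed that it characterizes smooth densities with integrable derivatives. Condition (K) is modelled on Kallenberg's criterion [5].

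For nonlinear equations, Bismut's method [6] needs a Lévy measure with a regular density. Picard [7] allows singular measures, but needs elliptic coefficients and a power-law amount of small jumps. Bracket conditions were studied by Takeuchi [8], Kunita [9] and Zhang [10]. Hao, Peng and Zhang [11] proved the theorem under the full Hörmander condition for $\nu=|z|^{-d-\alpha}dz$. To my knowledge, all earlier smoothness theorems for nonlinear pure-jump equations under general bracket conditions need a power-law lower bound on the small jumps.

Logarithmic conditions were reached for linear equations [12], and by Kulik [13] for additive finite-variation noise that jumps in all directions, with a nondegenerate drift. The main new content of Theorem A is that 1 implies 3 and 4.

For switching, the bracket condition was known to give absolute continuity [14, 15]. Smoothness was posed as an open question in [16]. It was proved in dimension one [17] and for special systems [18, 19]. The best general result is that of Benaïm and Tough [2] (see also [20]), which requires the fields and their *first* brackets to span on $K$. The authors of [2] conjectured that arbitrary brackets suffice, and also asked for an analytic proof.

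Theorems A and B assume bounded coefficients, a uniform bracket condition and canonical jumps. They therefore do not contain the results of [10, 11] on Itô equations and unbounded drifts. The necessity in Theorem A concerns the statement for all systems; a particular drift can smooth a singular noise [13]. I do not know whether condition 1 alone suffices for dependent coordinates driving noncommuting fields.

**Method.** We compare the jump generator with a diffusion operator built from the same vector fields, using the Rothschild–Stein estimate in dual form. That estimate loses nothing, so even a logarithmic gain from the noise survives the comparison. Logarithmic estimates as a route to hypoellipticity go back to Morimoto [21]. The regularizing weights and the almost-orthogonality argument below are classical devices.

## 2. A dual Rothschild–Stein inequality

In Sections 2 and 3, $\mathbb R^n$ is either $\mathbb R^d_x$ or $\mathbb R_t\times\mathbb R^d_x$, and $V_0,\dots,V_m$ are $C_b^\infty$ fields satisfying (H) on $\mathbb R^n$. In the second case $V_1,\dots,V_m$ involve only $x$. We write $\|\cdot\|$ for the norm of $L^2(\mathbb R^n)$. We put $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$ and $\|f\|_s=\|\langle D_x\rangle^sf\|$.

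The operators $X_j=V_j+\frac12\operatorname{div}V_j$ are skew-symmetric. A word $X_I$ in them has weight $|I|$, where $X_0$ counts 2 and the other letters count 1. Let $S^l$ be the space of $f$ with $X_If\in L^2$ for all $|I|\le l$. Set
$$L=1-X_0-\sum_{j\ge1}X_j^2,\qquad L^*=1+X_0-\sum_{j\ge1}X_j^2 .$$

We use one deep result: [22, Theorem 18]. See also [23, Theorem C].

**Rothschild–Stein theorem.** *Let $W_0,\dots,W_m$ be smooth real fields which, with their brackets, span at each point of an open set $\Omega$. Put $\mathcal H=W_0+\sum_{j\ge1}W_j^2$, and define $S^l(\Omega)$ using words in the $W_j$. Let $\Omega'\Subset\Omega$ and let $l\ge0$ be even. If $f,\mathcal Hf\in S^l(\Omega)$, then $f\in S^{l+2}(\Omega')$ and*
$$\|f\|_{S^{l+2}(\Omega')}\le C\big(\|\mathcal Hf\|_{S^l(\Omega)}+\|f\|_{S^l(\Omega)}\big).$$

**Lemma 1.** *Let $l$ be even. If $f,Lf\in S^l$, then $f\in S^{l+2}$ and $\|f\|_{S^{l+2}}\le C(\|Lf\|_{S^l}+\|f\|_{S^l})$. The same holds for $L^*$.*

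*Proof.* Up to a $C_b^\infty$ function, $-L$ and $-L^*$ have the form $\mathcal H$, with $W_j=V_j$ and $W_0=\pm V_0+\sum_j(\operatorname{div}V_j)V_j$. These fields satisfy (H) and define the same spaces $S^l$. Let $C(y)$ be the best constant in the theorem for $B(y,1)\Subset B(y,2)$. It suffices to show that $C(y)$ is bounded, and then to sum squares over a fine lattice.

Suppose it is unbounded. By Arzelà–Ascoli there are points $y_p$ with $C(y_p)\ge2^{p^2}$ such that the translated fields $W_j^{(p)}$ are within $2^{-p^2}$ of limits $W_j^{(\infty)}$ in $C^p(B(0,3))$. The limits satisfy the bracket condition. Take $\chi,\phi\in C_c^\infty(1,2)$ with $\phi\ne0$ and $\chi=1$ near $\operatorname{supp}\phi$. The fields
$$\widetilde W_j(x,\tau)=W_j^{(\infty)}(x)+\sum_p\chi(2^p\tau)\big(W_j^{(p)}-W_j^{(\infty)}\big)(x)$$
are smooth. Together with $\partial_\tau$ they satisfy the bracket condition on $B(0,2)\times(-\tau_0,\tau_0)$ for some $\tau_0>0$.

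Apply the theorem to $\widetilde W_0+\sum\widetilde W_j^2+\partial_\tau^2$ and to the functions $f(x)\phi(2^p\tau)$. Near their support, $\widetilde W_j=W_j^{(p)}$. We obtain $C(y_p)\le C2^{p(l+2)}$ for large $p$, a contradiction. ∎

By (H), each coordinate derivative is a $C_b^\infty$ combination of finitely many fields and brackets. Hence $\bigcap_lS^l=H^\infty(\mathbb R^n)$, and there is an integer $r\ge1$ with $\|f\|_1\le C\|f\|_{S^r}$. Put $\varepsilon=1/(2r)$.

On $H^\infty$ we have $\operatorname{Re}\langle Lf,f\rangle\ge\|f\|^2$, and likewise for $L^*$. So the closures of both operators are injective with closed range. A vector orthogonal to the range of one is annihilated by the other as a distribution. By Lemma 1 it lies in $H^\infty$, so it is zero. The closures are therefore bijective, and hence adjoint to each other.

Let $\Theta=(LL^*)^{1/2}\ge1$. Let $\mathcal D$ be the set of vectors with bounded spectral support for $\Theta$; it is a core for $L^*$. For $w\in\mathcal D$ and $k\ge0$ put
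$$w_k=\mathbf 1_{[4^k,4^{k+1})}(\Theta)w,\qquad\alpha_k=\|\Theta w_k\|,\qquad\text{so that}\quad\sum_k\alpha_k^2=\|L^*w\|^2 .$$

The vectors $w_k,\ L^*w_k,\ LL^*w_k,\dots$ have norms $\|\Theta^pw_k\|$, $p=0,1,2,\dots$. Iterating Lemma 1 gives $w_k\in H^\infty$ and $\|w_k\|_{S^{2p}}\le C_p4^{kp}\|w_k\|$. Integration by parts gives $\|X_Iw_k\|^2\le\|w_k\|_{S^{2|I|}}\|w_k\|$. Since $\|w_k\|\le4^{-k}\alpha_k$, we obtain
$$\|X_Iw_k\|_s\le C_I\,2^{(|I|-2+rs)k}\alpha_k\qquad(0\le s\le1),\tag{3}$$
first for $s=0$, then for $s=1$, and then by interpolation.

For $g\in\bigcup_sH^s(\mathbb R^n)$ define
$$N(g)=\sup\{|\langle g,w\rangle|:\ w\in\mathcal D,\ \|L^*w\|\le1\}.$$

**Lemma 2.** *For $u\in L^2$ and $1\le i,j\le m$,*
$$\|u\|=N(Lu),\qquad N(X_iX_jg)\le C\|g\|,\qquad N(g)+N(X_jg)\le C\|g\|_{-\varepsilon}.$$

*Proof.* The identity holds because $L^*\mathcal D$ is dense in $L^2$. The first inequality is dual to Lemma 1 with $l=0$. For the second, (3) gives $\|w_k\|_\varepsilon+\|X_jw_k\|_\varepsilon\le C2^{-k/2}\alpha_k$, which is summable. ∎

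## 3. The key estimate

Assume (2) and let $\kappa$ be a gauge. The operators $U_z=e^{z\cdot X}$ are unitary on $L^2$, and $\|U_zf\|_s\le e^{C_s|z|}\|f\|_s$. For constant fields one can take $C_s=0$. Define
$$A=\tfrac12\sum a_{ij}X_iX_j+\int(U_z-1-\mathbf 1_{|z|\le1}z\cdot X)\,\nu(dz),$$
$$\mathcal E(u)=-\operatorname{Re}\langle Au,u\rangle=\tfrac12\sum a_{ij}\langle X_iu,X_ju\rangle+\tfrac12\int\|U_zu-u\|^2\nu(dz).$$
By independence, $\mathcal E$ is the sum of the corresponding nonnegative forms $\mathcal E_\beta$ of the blocks. We shall use Taylor's formula
$$U_z-1-z\cdot X=(z\cdot X)^2\int_0^1(1-\tau)U_{\tau z}\,d\tau.\tag{4}$$

**Lemma 3.** *There is $C$, depending only on the fields and on $\varrho$, such that for $0<\theta<1$, all large $R\ge1/\theta$, $u\in H^\infty$ and $1\le i,j\le m$,*
$$N(X_iX_ju)\le C\Big(\theta\|u\|+\theta^{-1}\sqrt{\mathcal E(u)/\kappa(R)}+R^2\|u\|_{-\varepsilon}\Big).$$

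*Proof.* Write $\kappa=\kappa(R)$. Let $\beta$ be the block containing $j$, and let $z$ range over its coordinate subspace.

**Case (C).** Here $z\mapsto U_z$ is a unitary representation of a vector group. Let $\mu_u$ be the spectral measure of $u$. Then $\mathcal E_\beta(u)=\int\operatorname{Re}\psi_\beta\,d\mu_u$, so $\mu_u(|\xi|\ge R)\le\mathcal E(u)/\kappa$.

Take a smooth probability density $\phi$ supported in the unit ball, and put $\tilde u=\int\phi(z)U_{z/R^2}u\,dz$. The multiplier defining $u-\tilde u$ has modulus at most $\min(2,|\xi|/R^2)$. Hence
$$\|u-\tilde u\|\le R^{-1}\|u\|+2\sqrt{\mathcal E(u)/\kappa}.$$
Also $X_j\tilde u=-R^2\int\partial_j\phi(z)U_{z/R^2}u\,dz$, so $\|X_j\tilde u\|_{-\varepsilon}\le CR^2\|u\|_{-\varepsilon}$. Lemma 2 gives
$$N(X_iX_ju)\le C\|u-\tilde u\|+C\|X_j\tilde u\|_{-\varepsilon},$$
and the claim follows.

**Case (K).** Let $w\in\mathcal D$ with $\sum\alpha_k^2\le1$. We must bound $\sum_k\langle u,X_jX_iw_k\rangle$. By (3) with $s=\varepsilon$, the terms with $2^k<R$ contribute at most $CR^{1/2}\|u\|_{-\varepsilon}$.

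From now on $2^k\ge R$. Let $h_k=\theta2^{-k}$, and let $\nu_k=q_k\nu$, with $0\le q_k\le1$, be the measure given by (K) for $h=h_k$. Inverting its second-moment matrix gives a vector $b_k$ with
$$\int(b_k\cdot z)\,z\,\nu_k(dz)=e_j,\qquad|b_k|\le(\kappa h_k^2)^{-1},$$
where $e_j$ is the $j$th coordinate vector. By (4),
$$X_jX_iw_k=\int(b_k\cdot z)(U_z-1)X_iw_k\,\nu_k(dz)-G_k,\tag{5}$$
$$G_k=\int(b_k\cdot z)\int_0^1(1-\tau)\,(z\cdot X)^2U_{\tau z}X_iw_k\,d\tau\,\nu_k(dz).$$

*The first term of (5).* Put $F_k(z)=|z|q_k(z)/(\kappa h_k)$. For $l\ge k$,
$$\int F_kF_l\,d\nu\le\frac{\int|z|^2d\nu_l}{\kappa^2h_kh_l}\le\frac{m\varrho}{\kappa}2^{k-l}.$$
Hence $\|\sum_k\alpha_kF_k\|^2_{L^2(\nu)}\le C/\kappa$. We have $\|X_iw_k\|\le C2^{-k}\alpha_k$ and $\|U_z^*u-u\|=\|U_zu-u\|$. So these terms contribute at most
$$\frac C\theta\int\|U_zu-u\|\sum_k\alpha_kF_k(z)\,\nu(dz)\le\frac C\theta\sqrt{\mathcal E(u)/\kappa}.$$

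*The errors $G_k$.* For $1\le p\le m$ and $|z|\le1$, Taylor's formula gives
$$U_{-z}X_pU_z=\sum_{q<r}\frac{(-\operatorname{ad}z\cdot X)^qX_p}{q!}+O(|z|^r).$$
The remainder is measured from $\|\cdot\|_1$ to $\|\cdot\|$, since every iterated commutator is a first-order operator in $x$. With (3), this yields
$$\|X_pU_zX_Iw_k\|\le C_I2^{(|I|-1)k}\alpha_k\qquad(|z|\le2^{-k}).$$
Now $\int|b_k\cdot z||z|^2d\nu_k\le C\theta2^{-k}$, and $z\cdot X$ commutes with $U_{\tau z}$. Moving $U_{\tau z}$ to the left of both factors $z\cdot X$ gives
$$\|X_pG_k\|\le C\theta2^k\alpha_k .$$
Placing it between them gives
$$G_k=\sum_pX_pG_{k,p},\qquad\|G_{k,p}\|\le C\theta2^{-k}\alpha_k .$$
One integration by parts now shows that $|\langle G_k,G_l\rangle|\le C\theta^22^{-|k-l|}\alpha_k\alpha_l$. Thus $\|\sum_kG_k\|\le C\theta$, and the errors contribute at most $C\theta\|u\|$. ∎

**Proposition 4.** *Put $\mathcal P=X_0+A$. For all large $R$ and all $u\in H^2(\mathbb R^n)$,*
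$$\|u\|\le C_0\sqrt{\mathcal E(u)/\kappa(R)}+CR^2\|u\|_{-\varepsilon}+C\|\mathcal Pu\|_{-\varepsilon}.\tag{6}$$
*Here $C_0$ depends only on the fields, $a$ and $\varrho$, and $C$ is independent of $R$ and $u$.*

*Proof.* By density we may take $u\in H^\infty$. We have
$$Lu=u-\mathcal Pu+Au-\sum_{j\ge1}X_j^2u .$$
Let $A_J$ be the integral part of $A$. By Lemma 2,
$$\|u\|\le C\|u\|_{-\varepsilon}+C\|\mathcal Pu\|_{-\varepsilon}+C_a\sum_{i,j}N(X_iX_ju)+N(A_Ju).$$
Split $A_J$ at $|z|=\eta<1$. By (4) and Lemma 2, the small jumps contribute at most $C\|u\|\int_{|z|\le\eta}|z|^2d\nu$. Fix $\eta$ so that this is at most $\|u\|/4$. By (2) and Lemma 2, the remaining jumps and their compensator contribute at most $C_\eta\|u\|_{-\varepsilon}$.

Finally apply Lemma 3, with $\theta$ so small that its terms in $\|u\|$ total at most $\|u\|/4$. This $\theta$ depends only on the fields, $a$ and $\varrho$. ∎

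## 4. Frequency weights and the semigroup

In this section all operators act on $\mathbb R^d$. A *weight* is a smooth function $\omega>0$ with $|\partial^\alpha\omega(\xi)|\le C_\alpha\omega(\xi)\langle\xi\rangle^{-|\alpha|}$. We also write $\omega$ for the multiplier $\omega(D)$. For $b\in C_b^\infty$, the symbolic calculus [24, Chapter XVIII] gives
$$\omega\,b\,\omega^{-1}=b-i\sum_k(\partial_kb)\,(\partial_k\log\omega)(D)+(\text{an operator of order }-2).\tag{7}$$
All bounds here and below depend on $\omega$ only through the constants $C_\alpha$.

**Lemma 5.** *We have $\omega\mathcal L\omega^{-1}=X_0+A+J$, where*
$$\|Ju\|\le C\big(\mathcal E(u)^{1/2}+\|u\|\big)\qquad(u\in H^2).$$
*The same holds for $\mathcal L^*$, with $X_0$ and $A$ built from the fields $-V_j$.*

*Proof.* By (7), $\omega V_j\omega^{-1}=X_j+B_j$ with $B_j$ of order 0. So $B_j$ and $[X_i,B_j]$ are bounded on $L^2$. The drift contributes $B_0$ to $J$. The Gaussian part contributes $\sum a_{ij}B_iX_j$ plus a bounded operator, and $\|\sum_ja_{ij}X_ju\|^2\le C\mathcal E(u)$.

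Let $T_z=\omega e^{z\cdot V}\omega^{-1}=e^{z\cdot(X+B)}$. Its norm is at most $e^{C|z|}$, and equals 1 for constant fields. By (2), the jumps with $|z|>1$ contribute a bounded operator.

For $|z|\le1$, the operator $F(\tau)=T_{\tau z}U_{-\tau z}$ satisfies
$$F'=F\,U_{\tau z}(z\cdot B)U_{-\tau z}=F\,\big(z\cdot B+O(|z|^2)\big).$$
Thus $T_z=(1+z\cdot B)U_z+O(|z|^2)$ in operator norm. Equivalently,
$$T_z-1-z\cdot(X+B)=(U_z-1-z\cdot X)+(z\cdot B)(U_z-1)+O(|z|^2).$$
Integrating and applying Cauchy–Schwarz gives the bound on $J$.

Finally, $\mathcal L^*$ is given by (1) with $V_j$ replaced by $-X_j-\frac12\operatorname{div}V_j$, so the same proof applies. ∎

Lemma 5 implies
$$\operatorname{Re}\langle\omega\mathcal Lf,\omega f\rangle\le C\|\omega f\|^2\qquad(\omega f\in H^2),\tag{8}$$
and likewise for $\mathcal L^*$. Both operators map $H^{s+2}$ boundedly to $H^s$.

If $g\in H^{-s}$ and $(\mu-\mathcal L^*)g=0$ with $\mu$ large, then (8) with $\omega=\langle\xi\rangle^{-s-2}$ forces $g=0$. So $(\mu-\mathcal L)H^\infty$ is dense in $H^s$. By the Lumer–Phillips theorem, the closure of $\mathcal L$ generates a strongly continuous semigroup on each $H^s$. These semigroups are consistent, by the uniqueness that (8) provides.

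For $f\in H^\infty$ the orbit is therefore smooth in time with values in $H^\infty$. Itô's formula identifies it with $P_tf$.

## 5. Proofs of Theorems A and B

### Theorem B(a)

Let $C_0$ and $\varepsilon$ be the constants of Proposition 4 for $V_0-\partial_t,V_1,\dots,V_m$ on $\mathbb R^{1+d}$. Keeping $X_0$ for the spatial operator, we have $\mathcal P=X_0-\partial_t+A$. Put $c=\varepsilon/(32C_0^2)$.

Fix $T>0$, $s\in\mathbb R$, $0<\gamma<c\kappa_*T$ and $M\ge2\gamma+3$. Let $f\in H^\infty$ with $\|f\|_s=1$. For large $\Lambda$ define
$$\omega(\xi)=\langle\xi\rangle^s\Big(\frac{\langle\xi\rangle}{\langle\xi\rangle+\Lambda}\Big)^M,\qquad y(t)=\omega P_tf .$$
These are weights uniformly in $\Lambda$. All constants below are independent of $f$ and $\Lambda$. By (8),
$$\|y(t')\|\le C\|y(t)\|\le C^2\qquad(0\le t\le t'\le T).\tag{9}$$
Since $\omega\le\Lambda^{-M}\langle\xi\rangle^{s+M}$, we also have
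$$\|y(t)\|_{-M}+\|y'(t)\|_{-M-2}\le C\Lambda^{-M}.\tag{10}$$

Choose $\chi\in C_c^\infty(0,T)$ equal to 1 on $[T/10,9T/10]$. Choose $\phi\in C_c^\infty(T/10,9T/10)$ with $0\le\phi\le1$, $|\phi'|\le3/T$, and $\phi=1$ near $T/2$. Put
$$u(t,x)=\chi(t)\Lambda^{\gamma\phi(t)}y(t,x).$$
We claim that $\|u\|<1$ in $L^2(\mathbb R^{1+d})$ for all large $\Lambda$.

Suppose that $\|u\|\ge1$. Since $\phi=0$ on $\operatorname{supp}\chi'$, Lemma 5 gives
$$\mathcal Pu=-\gamma\phi'(\log\Lambda)\,u-\chi'y-Ju .$$
Since $\mathcal E(u)=-\operatorname{Re}\langle\mathcal Pu,u\rangle$, it follows that
$$\mathcal E(u)\le\frac{3\gamma}T(\log\Lambda)\|u\|^2+C\|u\|^2+C\mathcal E(u)^{1/2}\|u\| .$$
For large $\Lambda$ we deduce
$$\mathcal E(u)\le\frac{4\gamma}T(\log\Lambda)\|u\|^2,\qquad\|\mathcal Pu\|\le C(\log\Lambda)\|u\|.\tag{11}$$

By (10), $\|u\|_{-M-2}+\|\mathcal Pu\|_{-M-2}\le C\Lambda^{\gamma-M}\log\Lambda$. Splitting frequencies at $\langle\xi\rangle=\Lambda^{1/2}$ gives, for any $g$,
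$$\|g\|_{-\varepsilon}\le\Lambda^{-\varepsilon/2}\|g\|+\Lambda^{(M+2)/2}\|g\|_{-M-2}.$$
By the choice of $M$, therefore,
$$\|u\|_{-\varepsilon}+\|\mathcal Pu\|_{-\varepsilon}\le C\Lambda^{-\varepsilon/2}(\log\Lambda)\|u\| .$$
Insert this and (11) into (6) with $R=\Lambda^{\varepsilon/8}$, and divide by $\|u\|$:
$$1\le C_0\Big(\frac{4\gamma\log\Lambda}{T\,\kappa(\Lambda^{\varepsilon/8})}\Big)^{1/2}+C\Lambda^{-\varepsilon/4}\log\Lambda .$$
The right side has upper limit at most $(\gamma/(c\kappa_*T))^{1/2}<1$. This contradiction proves the claim.

The claim and (9) give $\|y(T)\|\le C\Lambda^{-\gamma}$. Hence
$$\|\mathbf 1_{\langle D\rangle\ge\Lambda}P_Tf\|_s\le C\Lambda^{-\gamma}\|f\|_s .$$
Summing over dyadic $\Lambda$ shows that $P_T:H^s\to H^{s+\gamma'}$ is bounded for every $\gamma'<\gamma$. Since $\gamma<c\kappa_*T$ was arbitrary, the mapping property follows.

The map $x\mapsto\partial^\alpha\delta_x$ is bounded and continuous into $H^{-\sigma}$ for $\sigma>|\alpha|+d/2$. So if $c\kappa_*T>k+d$, the kernel $p_T(x,x')=\langle P_T\delta_{x'},\delta_x\rangle$ belongs to $C_b^k$. ∎

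### Theorem B(b)

An invariant probability $\rho$ lies in $H^{-d}$ and satisfies $\mathcal L^*\rho=0$. For $s\ge0$ and $0<\delta\le1$, the functions
$$\omega_\delta(\xi)=\langle\xi\rangle^s\langle\delta\xi\rangle^{-s-d-2}\tag{12}$$
are weights uniformly in $\delta$. The function $u=\omega_\delta\rho$ lies in $H^2$, and $\|u\|_{-s-d}\le\|\rho\|_{-d}$.

Build $\mathcal P$ on $\mathbb R^d$ from the fields $-V_j$. Lemma 5 gives $\mathcal Pu=-Ju$. Hence $\mathcal E(u)\le C\|u\|^2$ and $\|\mathcal Pu\|\le C\|u\|$, uniformly in $\delta$. Fix $R$ so large that the first term on the right of (6) is at most $\|u\|/2$. Then (6) and interpolation give
$$\|u\|\le C\big(\|u\|_{-\varepsilon}+\|\mathcal Pu\|_{-\varepsilon}\big)\le\tfrac12\|u\|+C'\|u\|_{-s-d},$$
where we used $\|\mathcal Pu\|_{-s-d-2}\le C\|u\|_{-s-d}$. Letting $\delta\to0$ shows that $\rho\in H^s$. ∎

### Theorem A

Assume 1. For statement 3, use a single block. For statement 4, use one block per coordinate. In both cases (C) holds with $\kappa_*=\infty$, and Theorem B(a) applies.

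Each of 3 and 4 implies 2, by considering the equation $dx=dZ$.

Assume 2. Then $\int\langle\xi\rangle^{2k}e^{-2t\operatorname{Re}\psi(\xi)}d\xi<\infty$ for all $k$. We have $\operatorname{Re}\psi(\xi+\eta)\le2\operatorname{Re}\psi(\xi)+2\operatorname{Re}\psi(\eta)$. Integrating over the unit ball around $\xi$ gives $\langle\xi\rangle^{2k}e^{-4t\operatorname{Re}\psi(\xi)}\le C_k$ for every $k$. This implies 1. ∎

## 6. Proof of Theorem C

We modify the data away from $\Gamma$ so that the $v^i$ have compact support, and $Q$ is everywhere irreducible and constant outside a compact set. Then $\pi_i$ and $1/\pi_i$ belong to $C_b^\infty$. The set $\Gamma$ is forward invariant under $\bar v$, because the Bony–Brezis invariance criterion is preserved by convex combinations of vector fields.

**Step 1: a Lyapunov function.** Let $O\supset K$ be the open set where the fields and their brackets span. Take $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$ and $\zeta=1$ near $K$. The compact sets $\bar\varphi_t(\Gamma)$ decrease to $K$. So for large $T$ the function $\chi=(1-\zeta^2)\circ\bar\varphi_T$ vanishes near $\Gamma$. The function
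$$W=\int_0^T(1-\zeta^2)\circ\bar\varphi_t\,dt$$
lies in $C_b^\infty$ and satisfies $\bar v\cdot\nabla W=-1+\zeta^2+\chi$. We use only
$$\bar v\cdot\nabla W\le-\tfrac12+\zeta^2+\chi .\tag{13}$$
For constant $Q$, this inequality persists for nearby rate matrices, with the same $W,\zeta,\chi$.

**Step 2: the energy inequality.** Let $(\rho_i)$ be stationary. In the sense of distributions, $\operatorname{div}(v^i\rho_i)=\lambda\sum_j\rho_jQ_{ji}$. The measures $f_i=\rho_i/\pi_i$ therefore satisfy
$$v^i\cdot\nabla f_i+\frac{\operatorname{div}(\pi_iv^i)}{\pi_i}f_i=\lambda(\widehat Qf)_i,\qquad\widehat Q_{ij}=\frac{\pi_jQ_{ji}}{\pi_i}.$$
Let $\sigma>0$ and $s\ge0$. With the weight (12), define the real $H^2$ functions
$$u_i=\omega_\delta(e^{\sigma W}f_i),\qquad\bar u=\sum_i\pi_iu_i ,$$
and put
$$\|u\|^2=\sum_i\|u_i\|^2,\qquad\Delta^2=\sum_i\|u_i-\bar u\|^2 .$$
Below, unprimed constants are independent of $\lambda,\sigma,s,\delta$. Constants $C'$ may depend on $\lambda,\sigma,s$, but not on $\delta$.

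By (7),
$$v^i\cdot\nabla u_i=\lambda(\widehat Qu)_i+\sigma(v^i\cdot\nabla W)u_i+B_iu_i+(Su)_i .\tag{14}$$
Here $B_i$ has order 0 and $S$ has order $-1$, uniformly in $\delta$. Explicitly, $B_i$ is a fixed function plus a finite sum of fixed $C_b^\infty$ functions times the multipliers $\xi_l\partial_k\log\omega_\delta$. These multipliers are bounded by $2s+d+2$. Hence $\|B_i\|_{L^2\to L^2}\le C(1+s)$.

By irreducibility there is $g>0$ such that, pointwise,
$$-\sum_i\pi_iu_i(\widehat Qu)_i=\tfrac12\sum_{i\ne j}\pi_jQ_{ji}(u_i-u_j)^2\ge g\sum_i(u_i-\bar u)^2 .$$
Multiply (14) by $\pi_iu_i$, integrate, and sum over $i$. The left side is $O(\|u\|^2)$ after integration by parts. Thus
$$g\lambda\Delta^2\le\sigma I+C(1+s)\|u\|^2+C'\|u\|_{-1}\|u\|,\tag{15}$$
where $I=\sum_i\int\pi_i(v^i\cdot\nabla W)u_i^2\,dx$.

**Step 3: the bracket condition.** Choose a smooth $\chi_0$ that vanishes near $\operatorname{supp}\zeta$ and satisfies $1-\chi_0\in C_c^\infty(O)$. The family
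$$v^1,\dots,v^m,\ \chi_0\partial_1,\dots,\chi_0\partial_d$$
satisfies (H) on $\mathbb R^d$. Apply Section 2 to this family, with zero drift. The operators attached to the last $d$ fields annihilate $\zeta\bar u$. Hence, with $X_i=v^i+\frac12\operatorname{div}v^i$,
$$L(\zeta\bar u)=\zeta\bar u-\sum_{i=1}^mX_i^2\big(\zeta(\bar u-u_i)\big)-\sum_{i=1}^mX_i\big(X_i(\zeta u_i)\big).$$
By (14), $\|X_i(\zeta u_i)\|_{-\varepsilon}\le C'\|u\|_{-\varepsilon}$. Lemma 2 now gives
$$\|\zeta\bar u\|\le C\Delta+C'\|u\|_{-\varepsilon}.\tag{16}$$
The essential point is that the constant multiplying $\Delta$ does not depend on $\lambda$.

**Step 4: conclusion.** Since $\chi f_i=0$, we have $\chi u_i=(\chi-\omega_\delta\chi\omega_\delta^{-1})u_i$. So $\|\chi u_i\|\le C'\|u\|_{-1}$ by (7). Replace $u_i$ by $\bar u$ in $I$ and use (13):
$$I\le-\tfrac12\|\bar u\|^2+\|\zeta\bar u\|^2+C\Delta\|u\|+C'\|u\|_{-1}\|u\| .$$
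Also $\|u\|^2\le C(\|\bar u\|^2+\Delta^2)$. By (16) and Young's inequality there are $c_1,C_1>0$ with
$$I\le-c_1\|u\|^2+C_1\Delta^2+C'\|u\|_{-\varepsilon}\|u\| .$$
Take $\sigma=g\lambda/C_1$ in (15). The terms in $\Delta^2$ cancel, leaving
$$\Big(\frac{gc_1}{C_1}\lambda-C_2(1+s)\Big)\|u\|^2\le C'\|u\|_{-\varepsilon}\|u\| .$$

Put $c=gc_1/(2C_1C_2)$ and $s=c\lambda-1\ge0$. Then $\|u\|\le C'\|u\|_{-\varepsilon}$. By interpolation,
$$\|u\|\le C'\|u\|_{-s-d}\le C'\sum_i\|e^{\sigma W}f_i\|_{-d},$$
uniformly in $\delta$. Letting $\delta\to0$ gives $e^{\sigma W}f_i\in H^s$, and so $\rho_i\in H^{c\lambda-1}$.

For constant $Q$, inequality (13) and all unprimed constants are uniform over a neighbourhood of $Q$. Hence so is $c$. ∎
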